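\documentclass{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sh}{{\mathbb S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\hd}{\hat\partial}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title{On smooth solutions of the degenerate Weyl problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $g$ be a smooth metric on the two-sphere with Gauss curvature $K\ge0$. We prove that if $K^{1/k}$ is Lipschitz for some $k>2$, then the convex isometric embedding of $g$ in $\R^3$ is of class $C^s$ for every $s<1+k/2$. In particular, it is $C^\infty$ when all positive powers of $K$ are Lipschitz. The zero set of $K$ is arbitrary, and nothing is assumed about the mean curvature. We show that the exponent $1+k/2$ is optimal for every even $k$. The same regularity holds for the planar Monge--Amp\`ere equation $\det D^2u=f\ge0$.
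\end{abstract}
\maketitle

\section{Introduction}

We study convex solutions of the planar equation
\begin{equation}\label{eq}
\det D^2u=K\,(1+|Du|^2)^2
\end{equation}
when $K\ge 0$ may vanish on an arbitrary closed set. We ask which properties of $K$ force $u$ to have more than two derivatives.

The question comes from the Weyl problem. Let $g$ be a smooth metric on $\Sh^2$ with Gauss curvature $K$. If $K>0$, then by the work of L.~Nirenberg \cite{Ni} and A.~V.~Pogorelov \cite{Po} the metric is realized by a smooth convex surface in $\R^3$. If only $K\ge0$, then P.~Guan and Y.~Y.~Li \cite{GL} and J.~Hong and C.~Zuily \cite{HZ} showed that there is a convex isometric embedding
$$X:(\Sh^2,g)\to\R^3$$
of class $C^{1,1}$. It is unique up to rigid motions \cite{Po}, and we call it the {\em Weyl embedding} of $g$.

Guan and Li asked {\em which conditions on $g$ make $X$ more regular, for instance $C^{2,\alpha}$ or $C^{2,1}$}. Some condition is needed. There are analytic metrics for which $X\notin C^3$ (see \cite{BS}, \cite{Ia}). Very recently X.~Jiang and Y.~Shi \cite{JS} found a smooth metric, with a single zero of $K$, for which $X\notin C^2$.

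The known positive results concern special degeneracies. P.~Guan \cite{G} and P.~Guan and E.~Sawyer \cite{GS} proved smoothness near certain zeros of finite order, provided that one principal curvature stays away from zero. This hypothesis is not intrinsic. P.~Daskalopoulos and O.~Savin \cite{DS} dispensed with it for the model equation $\det D^2u=|x|^\alpha$, $\alpha>0$, and obtained $C^{2,\delta}$ regularity. Building on these works, S.~Li and X.~Su \cite{LS} proved that $X\in C^{2,1}$ if $K$ has finitely many zeros, all nondegenerate. Zeros of infinite order were treated by E.~Sawyer and R.~Wheeden \cite{SW} for right hand sides that are close to a function of one variable. See also \cite{RS} for radial solutions, and \cite{J} for metrics that are assumed to be regular in graph coordinates. To our knowledge, no intrinsic condition that allows $K$ to vanish was known to give a smooth embedding in the absence of symmetry.

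\medskip

We now state our results. In the first three theorems $g$ is a $C^\infty$ metric on $\Sh^2$ with $K\ge0$, and $X$ is its Weyl embedding. For non-integer $s$ we write $C^s$ for $C^{[s],s-[s]}$.

\begin{thm}\label{t1}
If $K^\gamma$ is Lipschitz for every $\gamma>0$, then $X\in C^\infty$.
\end{thm}

The function $K^{1/2}$ is always Lipschitz \cite{Gl}. The next theorem shows that the $C^{1,1}$ estimate is the case $k=2$ of a whole scale of estimates.

\begin{thm}\label{t2}
If $K^{1/k}$ is Lipschitz for some real $k>2$, then
$$X\in C^s\qquad\mbox{for every } s<1+\frac k2 .$$
In particular $X\in C^{2,\alpha}$ for some $\alpha>0$, and $X\in C^3$ if $k>4$.
\end{thm}

Both theorems follow from a criterion that also takes the size of the degenerate region into account. For $q>1$ we consider the condition
\begin{equation}\label{Aq}
|\sigma|\,\sup_\sigma|\nabla\sqrt K|\le A\,\Big(|\sigma|\,\sup_\sigma\sqrt K\Big)^{1-1/q}
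\end{equation}
for all geodesic segments $\sigma$ of length $|\sigma|\le1$. Here $A$ is a constant, and we set $\nabla\sqrt K=0$ on $\{K=0\}$. If $K^{1/k}$ is Lipschitz, then $|\nabla\sqrt K|\le C(\sqrt K)^{1-2/k}$, so \eqref{Aq} holds with $q=k/2$.

\begin{thm}\label{t3}
Assume \eqref{Aq} and let $2<s<1+q$. Then $X\in C^s$. Moreover, $X$ is smooth on the set where its second fundamental form $h$ is nonzero, and there
\begin{equation}\label{hest}
|\nabla^jh|\le C_j\,|h|^{1-\frac j{s-2}},\qquad j=1,2,\dots
\end{equation}
\end{thm}

The exponents cannot be raised.

\begin{thm}\label{t4}
Let $n\ge1$ and $m\ge2$ be integers, and let $q=n+1/m$. There is a smooth metric on $\Sh^2$, with $K>0$ except at one point, such that $K^{1/(2n)}$ is Lipschitz, \eqref{Aq} holds, and $X\notin C^s$ for every $s>1+q$.
\end{thm}

Letting $m\to\infty$, we see that the exponent in Theorem \ref{t2} is optimal for every even $k$. In particular, no single power of $K$ suffices in Theorem \ref{t1}.

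Our last result is the corresponding local statement for the standard Monge--Amp\`ere equation.

\begin{thm}\label{t5}
Let $u$ be a convex Alexandrov solution of $\det D^2u=f$ in a convex domain $U\subset\R^2$. Assume that $0\le f\in C^\infty(U)$ satisfies \eqref{Aq} on the line segments in $U$. Let $l$ be a supporting affine function of $u$ at $x_0$, and assume that $\{u=l\}$ is a compact subset of $U$. Then $u\in C^s$ near $x_0$ for every $s<1+q$.
\end{thm}

The compactness assumption holds if $u$ is strictly convex. It cannot be dropped, since every convex function of one variable solves the equation with $f=0$.

\medskip

The idea of the proof is the following. Consider a section $\{u<t\}$ of width $r$, and map it affinely to a set of unit size. By \eqref{Aq}, the new right hand side varies in the thin direction by roughly $(r^{1+q}/t)^{1/q}$ at most. Thus on a section with $r^s\le t$ it is almost a function of one variable, as in the eccentric sections of \cite{DS}. We show that a single such section controls all derivatives of $u$ at the base point, and bounds one second derivative from below. Applying this to the largest such section gives \eqref{hest}.

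The measure $K\,dx$ need not be doubling. Hence there is no compactness and there is no model solution, and we cannot iterate over sections as in \cite{DS}. Instead we use the smoothness of $g$ to show that the failure of doubling costs only a factor $t^{-\eps}$. We then prove the estimate in one section by maximum principles whose constants are polynomial in this factor.

\begin{rem}
Let $\varphi\ge0$ be any smooth function on $\Sh^2$ that is not identically zero. By solving a Poisson equation one finds, in each conformal class, a metric whose curvature is $\varphi$ times a positive smooth function. If $\varphi=\psi^{2n}$ with $\psi$ smooth, then $X\in C^s$ for all $s<n+1$. If $\varphi=e^{-1/\psi^2}$, then $X\in C^\infty$. So every closed proper subset of the sphere occurs as $\{K=0\}$ in Theorem \ref{t1}.
\end{rem}

\begin{rem}
Suppose that $K$ has finitely many zeros and is comparable to the $k$-th power of the distance to them. Then \eqref{Aq} holds with $q=1+k/2$ (take $m=1$ in Step 1 of Section \ref{s5}). The resulting exponent $2+k/2$ is that of the radial solution in \cite{DS}. We do not obtain the endpoint $s=1+q$, so for $k=2$ our result falls just short of \cite{LS}. We also point out that \eqref{Aq} is a sufficient condition only.
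\end{rem}

Section \ref{s2} collects notation and standard facts. Section \ref{s3} contains the estimate in one normalized section. Theorem \ref{t3}, and with it Theorems \ref{t1} and \ref{t2}, is proved in Section \ref{s4}. Theorems \ref{t4} and \ref{t5} are proved in Sections \ref{s5} and \ref{s6}.

\section{Preliminaries}\label{s2}

For a convex function $u$ with $u(0)=0$ and $Du(0)=0$ we write $S_t:=\{u<t\}$. We use two standard facts about convex functions on a bounded convex set $S\subset\R^2$ (see \cite{F}). First, comparison with a quadratic polynomial on the John ellipse gives
\begin{equation}\label{vol}
\sqrt\lambda\,|S|\le Ct\qquad\mbox{if $0\le u\le t$ and $\det D^2u\ge\lambda$ in $S$.}
\end{equation}
Second, if $u=t$ on $\partial S$, then Alexandrov's estimate reads
\begin{equation}\label{alex}
(t-u(x))^2\le C\diam(S)\,\dist(x,\partial S)\int_S\det D^2u .
\end{equation}

For a smooth function $\varphi$ on an interval of length $\tau$ we have the interpolation inequality
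\begin{equation}\label{interp}
\tau^j\sup|\varphi^{(j)}|\le C_n\big(\sup|\varphi|+\tau^n\sup|\varphi^{(n)}|\big),\qquad j<n.
\end{equation}
If $\varphi\ge0$ on $[-\tau,\tau]$, then Taylor's formula gives Glaeser's inequality
\begin{equation}\label{glaeser}
\varphi'(0)^2\le C\varphi(0)\big(\sup|\varphi''|+\tau^{-2}\varphi(0)\big).
\end{equation}

As in \cite{G}, \cite{SW} and \cite{DS}, we use the partial Legendre transform. If $u$ is smooth and $D^2u>0$ on a convex domain, then $y=(x_1,u_2(x))$ is a diffeomorphism onto its image. The function $w(y):=x_2u_2-u$ satisfies
\begin{equation}\label{leg}
w_1=-u_1,\qquad w_2=x_2,\qquad w_{22}=\frac1{u_{22}},\qquad w_{12}=-\frac{u_{12}}{u_{22}},
\end{equation}
and
\begin{equation}\label{weq}
\cL w:=w_{11}+a\,w_{22}=0,\qquad a(y):=\det D^2u(x(y)).
\end{equation}

\medskip

We turn to the Weyl problem. If $K>0$, then $X$ is smooth. By \cite{GL}, \cite{HZ} we have
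\begin{equation}\label{GLest}
|h|\le C_0,
\end{equation}
where $C_0$ depends only on $C^4$ bounds for $g$ and $g^{-1}$, and not on $\min K$. We will prove a priori estimates for $K>0$, and then use a conformal approximation of the type found in \cite{GL} and \cite{LS}.

\begin{lem}\label{approx}
Let $g$ be a smooth metric with $K\ge0$ that satisfies \eqref{Aq}. There are metrics $g_\omega$ with curvature $K_\omega>0$ that converge to $g$ in $C^\infty$ as $\omega\to0^+$, and that satisfy \eqref{Aq} with the same $q$ and a uniform constant. Moreover,
\begin{equation}\label{dK}
d\sqrt{K_\omega}=\vartheta_\omega\,d\sqrt K+O(\omega\sqrt{K_\omega}),\qquad 0\le\vartheta_\omega\le2 .
\end{equation}
\end{lem}

\begin{proof}
Let $K_*>0$ be the average of $K$. Solve $\Delta_g\varphi=K-K_*$ and set $g_\omega=e^{2\omega\varphi}g$. Then
$$K_\omega=e^{-2\omega\varphi}\big((1-\omega)K+\omega K_*\big),$$
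which gives \eqref{dK}.

Let $\sigma_\omega$ be a $g_\omega$-geodesic of length at most $1$, and let $P\in\sigma_\omega$. Let $\sigma$ be the $g$-geodesic with the same parameter interval and the same position and velocity at $P$. It stays within distance $C\omega$ of $\sigma_\omega$, so
$$\sup_\sigma K\le\sup_{\sigma_\omega}K+C\omega\le C\sup_{\sigma_\omega}K_\omega.$$
We apply \eqref{Aq} to $\sigma$, shortened to length $1$ if necessary. Together with \eqref{dK} this gives the required bound for $|\nabla\sqrt{K_\omega}|(P)$.
\end{proof}

Assume now that $K>0$. Fix a point of the surface and take its tangent plane to be $\{z=0\}$, with the surface in $\{z\ge0\}$. Let $\nu$ be the inner normal. By \eqref{GLest} and Blaschke's rolling theorem, the inner tangent ball of radius $1/C_0$ at any point lies in the convex body. Hence $1-\nu_3\le C_0z$. It follows that for $t\le t_0(C_0)$ the cap $\{z<3t\}$ is the graph of a convex function $u$ over $S_{3t}$, with
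\begin{equation}\label{cap}
|Du|\le C\sqrt t\le\tfrac12\quad\mbox{and}\quad|D^2u|\le C\quad\mbox{in }S_{3t},\qquad B_{c\sqrt t}\subset S_t .
\end{equation}
We call $u$ the {\em tangent graph} at the given point. It solves \eqref{eq}, and in these coordinates
\begin{equation}\label{chris}
h_{ij}=\frac{u_{ij}}{\sqrt{1+|Du|^2}},\qquad\Gamma^k_{ij}=\frac{u_k\,u_{ij}}{1+|Du|^2}.
\end{equation}
The coordinates depend on the solution. So only the covariant derivatives of $K$ are controlled in advance, and not its partial derivatives.

\smallskip
\noindent{\em Notation:} Outside Section \ref{s3}, the constants $c$, $C$ may depend on $C^\infty$ bounds for $g$ and $g^{-1}$, on $A$, and on the exponents involved. They never depend on $\min K$, on the base point, or on $t$.

\section{Right hand sides close to a function of one variable}\label{s3}

In this section $\Omega\subset[-1,1]^2$ is a convex domain containing $0$. The function $u$ is smooth with $D^2u>0$ near $\overline\Omega$, and
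$$u(0)=0,\qquad Du(0)=0,\qquad u=1\ \mbox{ on }\partial\Omega .$$
We assume that, for a diagonal matrix $B$,
\begin{equation}\label{neq}
\det D^2u=F(x)\,\Psi(Du),\qquad\Psi(P):=(1+|BP|^2)^2 .
\end{equation}
We denote by $\nabla$ the connection with Christoffel symbols
\begin{equation}\label{conn}
\Gamma^k_{ij}=b^k(Du)\,u_{ij},\qquad b(P):=\tfrac14D\log\Psi(P)=\frac{B^2P}{1+|BP|^2}.
\end{equation}
Tensors are measured by the Euclidean norm of their components. If $B=0$, then $\nabla=D$.

\begin{prop}\label{p1}
For each $N\ge3$ there is a constant $C_N$ with the following property. Let $\Lambda\ge2$ and $0<\eta\le\Lambda^{-C_N}$. Assume that in $\Omega$
\begin{equation}\label{H1}
|Du|\le\Lambda,\qquad|D\sqrt F|\le\Lambda,\qquad|\nabla^jF|\le\Lambda\quad(0\le j\le N),
\end{equation}
and
\begin{equation}\label{H2}
|\partial_2\sqrt F|\le\eta,\qquad|B|\le\eta .
\end{equation}
Then
$$u_{22}(0)\ge\Lambda^{-C_N},\qquad|D^ju(0)|\le\Lambda^{C_N}\quad(2\le j\le N).$$
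\end{prop}

Throughout the proof, $M$ denotes a quantity of the form $\Lambda^C$, where $C$ depends only on $N$ and may change from line to line. Since $\Lambda\ge2$, it absorbs numerical constants. We may assume that $\eta\le1/M$ for any such $M$. In particular $|BDu|\le1/2$. For such gradients $1\le\Psi\le2$, the function $\log\Psi$ is convex, and $b$ and the derivatives of $b$ and $\Psi$ are bounded by $C\eta$.

We start with a Pogorelov estimate. For degenerate right hand sides, estimates of this type are due to Z.~B{\l}ocki \cite{Bl}. We give the proof because we need the polynomial dependence on $\Lambda$.

\begin{lem}\label{l1}
We have $|D^2u|\le M$ in $\{u\le3/4\}$, and
\begin{equation}\label{F22}
|F_{22}|+|\nabla_{22}F|\le M\sqrt\eta\qquad\mbox{in }\{u\le1/2\}.
\end{equation}
\end{lem}

\begin{proof}
Let $e$ be a unit vector, and set $\lambda=u_{ee}$ and $\zeta=\frac78-u+\frac1{16}|x|^2$. Then $\zeta\le1$ in $\Omega$, $\zeta\le0$ on $\partial\Omega$, and $\zeta\ge1/8$ in $\{u\le3/4\}$. We work at a maximum point of
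$$G:=\log\lambda+\log\zeta+\frac{u_e^2}{2\Lambda^2}\qquad\mbox{in }\{\zeta>0\}.$$
It suffices to show that $\lambda\zeta\le M$ there, so we may assume $\lambda\ge1$.

Let $(u^{ij})=(D^2u)^{-1}$, $L=u^{ij}\partial_{ij}-4b\cdot D$, and
$$Q(\xi):=u^{ij}\xi_i\xi_j-(\xi\cdot e)^2/\lambda.$$
The form $Q$ is nonnegative and has $Du_e$ in its kernel. Hence $DG=0$ gives $Q(D\log\lambda)=Q(D\log\zeta)$. Differentiating \eqref{neq} and using the convexity of $\log\Psi$, we get
$$Lu_e=F_e/F,\qquad L\lambda\ge u^{ik}u^{jl}u_{ije}u_{kle}+(\log F)_{ee}.$$
In a $D^2u$-orthonormal basis that contains $e/\sqrt\lambda$ one sees that
$$u^{ik}u^{jl}u_{ije}u_{kle}\ge2u^{ij}\lambda_i\lambda_j/\lambda-\lambda_e^2/\lambda^2.$$
Also $F_{ee}=\nabla_{ee}F+\lambda\,b\cdot DF\ge-M\lambda$ and $F_e^2\le MF$. Therefore
$$L\log\lambda\ge Q(D\log\lambda)-M/F .$$
In two dimensions $u^{11}+u^{22}=\Delta u/(F\Psi)\ge\lambda/(2F)$, so
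$$L\log\zeta\ge\frac\lambda{16F}-\frac M\zeta-Q(D\log\zeta)-\frac M{\lambda\zeta^2}.$$
Adding $L(u_e^2/2\Lambda^2)\ge\lambda/\Lambda^2-1/F$, we find
$$0\ge LG\ge\frac\lambda{\Lambda^2}+\frac{\lambda-M}{16F}-\frac M\zeta-\frac M{\lambda\zeta^2}.$$
Either $\lambda\le M$, or the second term can be dropped. In both cases $\lambda\zeta\le M$.

In $\{u\le3/4\}$ we now have $|F_{22}-\nabla_{22}F|\le M\eta$ and $|\partial_2(\nabla_{22}F)|\le M$. A vertical segment of length $\sqrt\eta$ that starts in $\{u\le1/2\}$ stays in this set. Since $|F_2|\le M\eta$, the segment contains a point where $|F_{22}|\le M\sqrt\eta$. This gives \eqref{F22}.
\end{proof}

Next we find, on each side of the origin, a vertical strip in which the equation is nondegenerate.

\begin{lem}\label{l2}
There are $\rho\ge1/M$ and $\xi^-<0<\xi^+$ such that
$$F\ge\rho\qquad\mbox{in }\Omega\cap\{|x_1-\xi^\pm|\le\rho\},$$
and such that the rectangles
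$$R_\tau:=[\xi^--\tau\rho,\ \xi^++\tau\rho]\times[-\tau/10,\ \tau/10],\qquad0<\tau\le1,$$
lie in the image of $\{u<1/2\}$ under the map $x\mapsto y=(x_1,u_2)$.
\end{lem}

\begin{proof}
Let $M_0$ be the bound for $D^2u$ in Lemma \ref{l1}, and let
$$E:=\{x\in\Omega:\ 1/40\le u_1\le1/20,\ \ |u_2|\le10^{-4}/M_0\}.$$
On $E$ we have $u\le x\cdot Du\le1/8$. Moreover $Du(x)=Hx$, where $H=\int_0^1D^2u(\tau x)\,d\tau$ satisfies $0<H\le M_0I$. Thus $x\cdot Du\ge|Du|^2/M_0>|x_2u_2|$, and so $x_1>0$ on $E$.

Since $Du(\Omega)\supset B_{1/2}$, we have $\int_EF\Psi=|Du(E)|\ge1/M$. Hence $F(x^+)\ge1/M$ at some point $x^+\in E$, and we set $\xi^+=x_1^+$. If $x\in\Omega$ and $|x_1-\xi^+|\le\rho$, then
$$|\sqrt F(x)-\sqrt F(x^+)|\le\Lambda\rho+2\eta.$$
This gives the first claim for a suitable $\rho\le1/(8\Lambda)$. We find $x^-$ and $\xi^-$ in the same way.

The discs of radius $\rho$ about $x^\pm$ lie in the convex set $\{u\le1/4\}$. So each vertical line with $\xi^--\rho\le x_1\le\xi^++\rho$ meets this set. Its chord in $\{u\le1/2\}$ has length at most $2$. Therefore $u_2\le-1/8$ at the lower end of the chord and $u_2\ge1/8$ at the upper end.
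\end{proof}

From now on we work in $R_1$ with the partial Legendre transform $w$. It solves \eqref{weq} with
$$a=F(y_1,w_2)\,\Psi(-w_1,y_2).$$
Subscripts on $F$ and $u$ still refer to the $x$ variables. The cutoff functions below depend on $y_1$ only in the two strips, where $a\ge1/M$. This choice comes from the study of the operator $\partial_1^2+|y_1|^\alpha\partial_2^2$ in \cite[Section 2]{DS}.

The following lower bound for $u_{22}$ is the main step. We prove it by doubling the vertical variable, in the spirit of Kruzhkov \cite{Kr} and Ishii--Lions \cite{IL}. The point is that at a contact pair the unknown quantity $w_{22}$ is bounded by the test function.

\begin{lem}\label{l3}
We have $w_{22}\le M$ in $R_{1/2}$.
\end{lem}

\begin{proof}
Let $v=w_2$ and $p=w_{22}>0$. Note that $|v|=|x_2|\le1$. Differentiating \eqref{weq} and using \eqref{leg}, we obtain
\begin{equation}\label{veq}
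\cL v=-F_2\Psi\,p^2-F\,p\;D\Psi\cdot(u_{12}\,p,\,1).
\end{equation}
Choose a smooth function $\kappa(y_1)\ge0$ that vanishes on $R_{1/2}$, equals $1$ on the vertical sides of $R_1$, and has $|\kappa'|+|\kappa''|\le C\rho^{-2}$. Let $\phi=3-y_1^2\in[2,3]$. By Lemma \ref{l2} there is $M_1\le M$ such that
$$|2\phi'\kappa'+\phi\kappa''|\le M_1a\qquad\mbox{in }R_1.$$
Set $M_2=M_1+800$.

Fix $\bar y\in R_{1/2}$. We consider pairs $y^\pm=(y_1,y_2^\pm)\in R_1$ with $d:=y_2^+-y_2^-\in[0,1/5]$, and we indicate values at these points by superscripts. We claim that
\begin{equation}\label{claim}
v^+-v^-\le\phi H_0,
\end{equation}
where
$$H_0:=M_2(d-d^2)+\kappa(y_1)+400\big[(y_2^+-\bar y_2)^2+(y_2^--\bar y_2)^2\big].$$
Taking $y^-=\bar y$ and $d\to0$ then gives $p(\bar y)\le3M_2$.

Suppose that \eqref{claim} fails. Then there is a constant $m>0$ such that, with $H=H_0+m$, we have $v^+-v^-\le\phi H$ for all pairs and equality for some pair. At this pair $d>0$ and $0<H\le1$. Thus $H_0<1$, and both points are interior to $R_1$.

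The first order conditions in $y_2^\pm$ give
$$p^\pm=\phi\big[M_2(1-2d)\pm800(y_2^\pm-\bar y_2)\big],$$
and hence
\begin{equation}\label{first}
p^\pm\le M,\qquad|p^+-p^-|\le C\sqrt H .
\end{equation}
The second order conditions in $y_2^+$, $y_2^-$ and $y_1$, taken separately, give
$$\pm v_{22}^\pm\le\phi\,(800-2M_2)\le-M_2,\qquad v_{11}^+-v_{11}^-\le-2H+M_1a^+ .$$
Consequently
\begin{equation}\label{second}
(\cL v)^+-(\cL v)^-\le-(H+a^++a^-).
\end{equation}

On the other hand, the corresponding points in the $x$ plane are the ends of a vertical segment in $\{u<1/2\}$ of length $v^+-v^-\le3H$. From Lemma \ref{l1}, \eqref{H2} and \eqref{first} we find
$$|F_2^+-F_2^-|\le M\sqrt\eta\,H,\qquad|F_2^+|\le2\eta\sqrt{a^+},\qquad|(\Psi p^2)^+-(\Psi p^2)^-|\le M\sqrt H .$$
The last term in \eqref{veq} is bounded by $M\eta\,a^\pm$ at $y^\pm$. Therefore
$$|(\cL v)^+-(\cL v)^-|\le M\sqrt\eta\,(H+a^++a^-).$$
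This contradicts \eqref{second} when $M\sqrt\eta<1$.
\end{proof}

\begin{lem}\label{l4}
For $2\le j\le N$ we have $|D^jw|\le M$ in $R_{1/j}$.
\end{lem}

\begin{proof}
The case $j=2$ follows from \eqref{leg}, \eqref{weq} and Lemmas \ref{l1} and \ref{l3}. Let $j\ge3$ and assume the result up to order $j-1$. We work in $R_{1/(j-1)}$.

Since $F$ is not slowly varying in $x_1$, we use the weighted derivatives $\hd=(\delta\partial_1,\partial_2)$, where $\delta\in(0,1)$ will be chosen of the form $1/M$. Until then the constants $M$ do not depend on $\delta$, and we assume $\eta\le\delta^2$. We write $|\varphi|_a^2=\varphi_1^2+a\varphi_2^2$ and
$$Z_i^2:=\sum_{|\beta|=i}(\hd^\beta w)^2,\qquad E_i^2:=\sum_{|\beta|=i}|\hd^\beta w|_a^2 .$$
Thus $Z_i\le M$ for $2\le i<j$, and
\begin{equation}\label{aZ}
aZ_j^2\le ME_{j-1}^2 .
\end{equation}

\smallskip
\noindent{\em Step 1: the derivatives of $a$.} Let
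$$Y=(x_1,x_2,u_1,u_2)=(y_1,w_2,-w_1,y_2).$$
By \eqref{conn} we have $\Gamma^k_{il}\,dx_l=b^k\,du_i$. So the differential of a component of $\nabla^nF$ is a sum of terms $(\nabla^{n+1}F)\,dx_l$ and $b^k\,(\nabla^nF)\,du_i$. By induction, $\hd^\gamma a$ is a sum of terms
$$c\ \hd^{\gamma_1}Y_{i_1}\cdots\hd^{\gamma_n}Y_{i_n},\qquad\gamma_1+\dots+\gamma_n=\gamma,\quad\gamma_l\neq0,$$
with $|c|\le M$. The coefficients have the following additional properties.

\begin{itemize}
\item If $u_1$ or $u_2$ occurs among the factors, then $c$ contains $b$ or a derivative of $b$ or $\Psi$. Hence $|c|\le M\eta$.
\item If $n=1$, then $c$ is $F_l\Psi$ or $F\Psi_{P_l}$. Hence $|c|\le M\sqrt a$ for the factor $x_1$, and $|c|\le M\eta\sqrt a$ for the other three.
\item If $n=2$ and both factors are $x_2$, then $c$ is a multiple of $\Psi\nabla_{22}F$. Hence $|c|\le M\delta$ by \eqref{F22}.
\end{itemize}

As for the factors, $\hd^\gamma x_1$ equals $\delta$ for $\gamma=(1,0)$ and vanishes otherwise. We have $|\hd^\gamma Y|\le M$ if $|\gamma|\le j-2$, and $\sqrt a\,|\hd^\gamma Y|\le ME_{|\gamma|}$ if $|\gamma|\ge2$. If $|\gamma|=j-1$, then $|\hd^\gamma x_2|\le Z_j$, $|\hd^\gamma u_1|\le Z_j/\delta$ and $\hd^\gamma u_2=0$. It follows that
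\begin{equation}\label{da}
\begin{gathered}
|\hd a|\le M\delta\sqrt a,\qquad|\hd^2a|\le M\delta(1+E_2),\\
|\hd^ia|\le M(1+E_{j-1})\quad(i\le j-1),\\
|\hd^ia|\le M+M\delta(Z_j+E_j)\quad(i\le j).
\end{gathered}
\end{equation}

\smallskip
\noindent{\em Step 2: differential inequalities.} From \eqref{weq},
$$\cL\hd^\beta w=-\sum_{0<\gamma\le\beta}\binom\beta\gamma\,\hd^\gamma a\ \hd^{\beta-\gamma}w_{22}.$$
The terms with $|\gamma|=1$ are bounded by $M\delta E_{|\beta|}$. Using \eqref{da} for the others, we get
\begin{equation}\label{Lw}
|\cL\hd^\beta w|\le\begin{cases}
M\delta(1+E_2),&|\beta|=2,\\
M(1+E_{j-1}),&|\beta|=j-1,\\
M+M\delta\big(E_j+(1+E_2)Z_j\big),&|\beta|=j.
\end{cases}
\end{equation}
Since $\cL Z_i^2=2E_i^2+2\sum_{|\beta|=i}\hd^\beta w\,\cL\hd^\beta w$, the first two cases give
\begin{equation}\label{LZ}
\cL Z_2^2\ge E_2^2-M\delta,\qquad\cL Z_{j-1}^2\ge E_{j-1}^2-M .
\end{equation}
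Choose $\mu\ge1/M$, independent of $\delta$, such that $\mu(1+Z_2^2)\le1/200$. Set
$$\Theta:=1+\mu(y_1^2+Z_2^2)\in[1,2].$$
For small $\delta$ we have
\begin{equation}\label{Theta}
\cL\Theta\ge\mu(1+E_2^2),\qquad|\Theta|_a^2\le4\mu^2(1+Z_2E_2)^2\le\frac\mu{50}(1+E_2^2).
\end{equation}

\smallskip
\noindent{\em Step 3: the maximum principle.} Let $\chi=\chi_1(y_1)\chi_2(y_2)$ be a cutoff function supported in the interior of $R_{1/(j-1)}$ and equal to $1$ on $R_{1/j}$. By Lemma \ref{l2} we can arrange that $|\chi|_a^2+|\cL\chi|\le Ma$. Let $V=\chi^2\Theta$. Then
$$\cL V\ge\chi^2(\cL\Theta-|\Theta|_a^2)-Ma.$$
The cross term in $\cL(VZ_j^2)$ is bounded by
$$4|V|_aZ_jE_j\le\chi^2E_j^2+(8\chi^2|\Theta|_a^2+Ma)Z_j^2 .$$
With \eqref{Theta} this yields
$$\cL(VZ_j^2)\ge\chi^2\Big[E_j^2+\frac{3\mu}4(1+E_2^2)Z_j^2-CZ_j\max_{|\beta|=j}|\cL\hd^\beta w|\Big]-MaZ_j^2 .$$
We insert the third case of \eqref{Lw}, and fix $\delta$ so that $M\delta$ is a small multiple of $\mu$. Then
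$$\cL(VZ_j^2)\ge\frac\mu2\chi^2Z_j^2-M-MaZ_j^2 .$$
By \eqref{aZ} and \eqref{LZ}, there is $M_3\le M$ such that $G:=VZ_j^2+M_3Z_{j-1}^2$ satisfies
$$\cL G\ge\frac\mu2\chi^2Z_j^2-M.$$
At a maximum point of $G$, either $\chi=0$ or $\cL G\le0$. In both cases $G\le M$. Hence $|D^jw|\le C\delta^{-j}Z_j\le M$ in $R_{1/j}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p1}]
The point $x=0$ corresponds to $y=0\in R_{1/N}$. Lemma \ref{l3} gives $u_{22}(0)\ge1/M$. By Lemma \ref{l1}, the map $y\mapsto x=(y_1,w_2)$ has Jacobian $w_{22}\ge1/M$. So, by Lemma \ref{l4}, the derivatives of its inverse at $0$ are bounded by $M$ up to order $N-1$. Since $Du=(-w_1,y_2)$, the chain rule gives $|D^ju(0)|\le M$ for $j\le N$.
\end{proof}

\section{Proof of Theorem \ref{t3}}\label{s4}

Until the last step of this section we assume that $K>0$, that $u$ is the tangent graph at some point, and that $t\le t_0$. We write
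$$\alpha\lessapprox\beta\qquad\mbox{if for every $\eps>0$ we have }\ \alpha\le C_\eps\,t^{-\eps}\beta .$$

On the closed cap over $\overline S_{3t}$ the height function has Hessian $\nabla^2z=\nu_3h>0$. So the cap has strictly convex boundary, and a shortest path in the cap between two of its points is a geodesic. By \eqref{cap}, its length lies between $d$ and $2d$, where $d$ is the distance between the projections of its ends.

The next lemma takes the place of the doubling property.

\begin{lem}\label{l5}
We have $\ \sup_{S_{3t}}\sqrt K\lessapprox t/|S_{3t}|$.
\end{lem}

\begin{proof}
Let $K$ attain its maximum $\bar K$ over $\overline S_{3t}$ at the point $P$. We may assume that $\sqrt{\bar K}\ge C_1t^{3/2}$ with $C_1$ large, since otherwise there is nothing to prove.

For $Q\in S_{3t}$ let $(x(\tau),z(\tau))$, $0\le\tau\le1$, be a geodesic as above from $P$ to $Q$. Its acceleration is a nonnegative multiple of the inner normal, so $\ddot x=-\ddot z\,Du$ and $\ddot z\ge0$. Let $\mathcal G\ge0$ be the Dirichlet Green function of $[0,1]$. The integral $\int\mathcal G\ddot z$ is the gap between $z$ and its chord, and is at most $3t$. By \eqref{cap},
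\begin{equation}\label{straight}
|x(\tau)-P-\tau(Q-P)|\le C\sqrt t\int_0^1\mathcal G(\tau,\cdot)\,\ddot z\le Ct^{3/2}.
\end{equation}

The function $\varphi(\tau)=K(x(\tau))$ satisfies $0\le\varphi\le\bar K=\varphi(0)$ and $|\varphi^{(n)}|\le C_n$. We apply \eqref{interp} on intervals of length $t^\eps$, with $n\eps\ge3$, and get $|\varphi'|\le C_\eps t^{-\eps}\bar K$. Hence $\varphi(\tau_0)\ge\bar K/2$ for $\tau_0=c_\eps t^\eps$.

Since $\sqrt K$ is Lipschitz by \eqref{glaeser}, it follows from \eqref{straight} that $K\ge\bar K/4$ on the convex set $P+\tau_0(S_{3t}-P)$. Now \eqref{vol} gives $\sqrt{\bar K}\,\tau_0^2\,|S_{3t}|\le Ct$.
\end{proof}

Suppose that for some orthonormal coordinates and some numbers $\ell,r\le C$ we have
\begin{equation}\label{box}
S_{3t}\subset[-\ell,\ell]\times[-r,r],\qquad|S_{3t}|\ge\ell r/2 .
\end{equation}
The following proposition does not use \eqref{Aq}.

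\begin{prop}\label{p2}
Given $\delta,\eps>0$ and $N\ge3$, there is $t_1>0$ with the following property. If $t\le t_1$, if \eqref{box} holds, and if
\begin{equation}\label{thin}
\ell\,r^2\,\sup_{S_{3t}}|\partial_2\sqrt K|\le t^{1+\delta},
\end{equation}
then
$$u_{22}(0)\ge t^{1+\eps}r^{-2},\qquad|D^ju(0)|\le t^{1-\eps}\min\{\ell,r\}^{-j}\quad(2\le j\le N).$$
\end{prop}

\begin{proof}
Let $\tilde u(x)=t^{-1}u(\ell x_1,rx_2)$ and $\Omega_i=\{\tilde u<i\}$ for $i=1,2,3$. Then $\tilde u$ solves \eqref{neq} with
$$F=\Big(\frac{\ell r}t\Big)^2K,\qquad B=\begin{pmatrix}t/\ell&0\\0&t/r\end{pmatrix}.$$
By \eqref{chris}, the connection \eqref{conn} is the Levi-Civita connection of $g$ written in the new coordinates. From \eqref{cap}, \eqref{thin} and Lemma \ref{l5} we have in $\Omega_3$
$$|B|\le C\sqrt t,\qquad|D^2\tilde u|\le C/t,\qquad|\partial_2\sqrt F|\le t^\delta,\qquad F\lessapprox1 .$$
By \eqref{alex}, $\dist(\Omega_2,\partial\Omega_3)\gtrapprox1$. Therefore $|D\tilde u|\lessapprox1$ in $\Omega_2$, and $\dist(\Omega_1,\partial\Omega_2)\gtrapprox1$. Moreover
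$$|\Gamma^k_{ij}|\le|B|^2|D\tilde u||D^2\tilde u|\lessapprox1\qquad\mbox{in }\Omega_2.$$

Fix $\eps'>0$ and let $t$ be small. By these bounds, a geodesic that starts in $\Omega_1$ with coordinate velocity $e$, $|e|=1$, stays in $\Omega_2$ for times $|\tau|\le t^{\eps'}$. Its speed with respect to $g$ is at most $C$. So the restriction $\varphi(\tau)$ of $F$ to this geodesic satisfies
$$0\le\varphi\le t^{-\eps'},\qquad|\varphi^{(n)}|\le C_nt^{-2}.$$
From \eqref{interp} with $n\eps'\ge2$ we get $|\varphi^{(j)}|\le Ct^{-(j+1)\eps'}$. We combine this with \eqref{glaeser} and recall that $\eps'$ is arbitrary. It follows that
$$|\nabla^jF(e,\dots,e)|\lessapprox1,\qquad|D\sqrt F|\lessapprox1\qquad\mbox{in }\Omega_1 .$$
By polarization, this bounds the symmetric part of $\nabla^jF$.

By the Ricci identity on a surface, the remaining part is a linear combination of the tensors $g\otimes\nabla^iK\otimes\nabla^{j-2-i}F$, with indices permuted and with no contractions. The components of $g$ and of $\nabla^iK$ are bounded, because the coordinate fields have bounded length. By induction on $j$ we conclude that $|\nabla^jF|\lessapprox1$ in $\Omega_1$.

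Thus for any $\eps'>0$ and small $t$, the hypotheses \eqref{H1} and \eqref{H2} hold in $\Omega_1$ with $\Lambda=t^{-\eps'}$ and $\eta=t^{\min\{\delta,1/3\}}$. We choose $\eps'$ with $C_N\eps'<\min\{\delta,1/3,\eps\}$, apply Proposition \ref{p1}, and scale back.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
{\em Step 1: the choice of the section.} Fix $s<s'<1+q$, an integer $N\ge 3$, and a small $\eps>0$. Let $\ell=\ell(t)$ be the diameter of $S_{3t}$, and let $r=r(t)\le\ell$ be its minimal width. If the $x_2$ axis is the direction of minimal width, then \eqref{box} holds.

Every point of the cap is an end of a geodesic in the cap whose length lies between $c\ell$ and $\min\{1,2\ell\}$. So \eqref{Aq} and Lemma \ref{l5} give
$$\ell\sup_{S_{3t}}|\nabla\sqrt K|\le C\Big(\ell\sup_{S_{3t}}\sqrt K\Big)^{1-1/q}\lessapprox\Big(\frac tr\Big)^{1-1/q}.$$
Suppose that
\begin{equation}\label{rt}
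r(t)^{s'}\le t.
\end{equation}
Then
$$\frac{\ell r^2}t\sup_{S_{3t}}|\partial_2\sqrt K|\lessapprox\Big(\frac{r^{1+q}}t\Big)^{1/q}\le t^{2\delta},\qquad2\delta:=\frac1q\Big(\frac{1+q}{s'}-1\Big)>0 .$$
Hence there is $t_1\in(0,1)$ such that Proposition \ref{p2}, with $\eps/s'$ in place of $\eps$, applies to every $t\le t_1$ that satisfies \eqref{rt}.

Since $D^2u(0)>0$ and $s'>2$, the inequality \eqref{rt} holds for all sufficiently small $t$. As $r(t)$ is continuous, there is a largest $t\le t_1$ for which it holds. Either $r^{s'}=t$, or $t=t_1$ and $r\ge c$ by \eqref{cap}. In both cases $r\le1$ and $r^{s'}\le t\le Cr^{s'}$. We obtain
\begin{equation}\label{point}
u_{22}(0)\ge c\,r^{s'-2+\eps},\qquad|D^ju(0)|\le C\,r^{s'-j-\eps}\quad(2\le j\le N).
\end{equation}

\smallskip
\noindent{\em Step 2: the proof of \eqref{hest}.} By \eqref{chris}, the tensor $\nabla^jh(0)$ is a sum of products $D^{i_1}u(0)\cdots D^{i_n}u(0)$ with $i_l\ge2$ and $\sum(i_l-1)=j+1$. Thus at the base point
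$$|h|\ge c\,r^{s'-2+\eps},\qquad|\nabla^jh|\le C\,r^{s'-2-j-\eps}\quad(0\le j\le N-2).$$
The case $j=0$ bounds $r$ from below in terms of $|h|$. Therefore
$$|\nabla^jh|\le C|h|\,r^{-j-2\eps}\le C|h|^{1-\frac{j+2\eps}{s'-2-\eps}}.$$
Since $|h|\le C$, this implies \eqref{hest} when $\eps$ is small. The base point and $N$ were arbitrary.

\smallskip
\noindent{\em Step 3: the H\"older bound.} Increasing $s$ if necessary, we may write $s=2+n+\alpha$ with $n\ge0$ an integer and $0<\alpha<1$. Let $T=\nabla^nh$ and $d=|h|^{1/(s-2)}$. By \eqref{hest},
$$|T|\le Cd^\alpha,\qquad|\nabla T|\le Cd^{\alpha-1}.$$
So $|T|^{1/\alpha-1}|\nabla T|\le C$, and the tensor $|T|^{1/\alpha-1}T$ is Lipschitz. The inverse of the map $T\mapsto|T|^{1/\alpha-1}T$ is $\alpha$-H\"older. Hence $\|h\|_{C^{s-2}}\le C$. The Gauss formula $\nabla^2X=h\nu$ then gives $\|X\|_{C^s}\le C$, after a translation.

\smallskip
\noindent{\em Step 4: the limit.} For $K\ge0$ we apply these estimates to the metrics $g_\omega$ of Lemma \ref{approx}. A subsequence of their embeddings converges in $C^2$ to a convex isometric embedding of $g$, which is $X$ up to a rigid motion. The $C^s$ bound passes to the limit. On compact subsets of $\{h\ne0\}$, the estimate \eqref{hest} bounds derivatives of all orders uniformly in $\omega$. So $X$ is smooth there and satisfies \eqref{hest}.
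\end{proof}

\section{Proof of Theorem \ref{t4}}\label{s5}

We join two symmetric metrics whose embeddings bend in different directions at the zero of $K$. A deformation of this kind was used by Jiang and Shi \cite{JS} for their counterexample. Here it produces a point where $h=0$, and Proposition \ref{p2} limits the regularity at that point.

We identify $\Sh^2$ with $\R^2\cup\{\infty\}$ by stereographic coordinates $\xi$, and set
$$\varrho(\xi):=(\xi_1^{2m}+\xi_2^2)^{1/2}.$$
We call a smooth metric {\em admissible} if it is conformal to the round metric, it is invariant under the two reflections $\xi_i\mapsto-\xi_i$, and its curvature is positive away from $0$ and comparable to $\varrho^{2n}$ near $0$.

\medskip
\noindent{\em Step 1: admissible metrics satisfy the hypotheses.} Since $0\le K\le C\varrho^{2n}$, the Taylor series of $K$ at $0$ contains only monomials $\xi_1^i\xi_2^j$ with $i/m+j\ge2n$. Hence, near $0$,
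\begin{equation}\label{Kder}
|\partial_1\sqrt K|\le C\varrho^{n-1/m},\qquad|\partial_2\sqrt K|\le C\varrho^{n-1}.
\end{equation}
In particular $K^{1/(2n)}$ is Lipschitz.

Let $\sigma$ be a geodesic in a small neighborhood of $0$, and let $d=\max_\sigma\varrho$. Then $|\sigma|\le Cd^{1/m}$, that is, $|\sigma|d^n\le Cd^q$. Therefore
$$|\sigma|\,d^{n-1}\le C(|\sigma|\,d^n)^{1-1/q},$$
which gives \eqref{Aq}. On all other geodesics $\sup K\ge c$, and \eqref{Aq} holds because $\sqrt K$ is Lipschitz.

\medskip
\noindent{\em Step 2: an admissible metric with $h(0)=0$.} Consider the polynomials
$$u^0=\frac{x_1^2}2+\int_0^{x_2}(x_2-\tau)\varrho^{2n}(x_1,\tau)\,d\tau,\qquad u^1=\frac{x_2^2}2+\int_0^{x_1}(x_1-\tau)\varrho^{2n}(\tau,x_2)\,d\tau .$$
They are even in each variable, and $|u^i_{12}|\le C|x|\varrho^{2n-1}$. So
$$\det D^2u^i=(1+O(|x|^2))\,\varrho^{2n},$$
and they are convex near $0$. We intersect the epigraph of $u^i$ with $\{z\le c-|x|^2\}$ for a small $c$, and round off the edge by a regularized maximum. This gives a smooth closed convex surface, symmetric in the planes $\{x_1=0\}$ and $\{x_2=0\}$, with $K>0$ except at the origin.

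Uniformize this surface so that its lowest and highest points go to $0$ and $\infty$, and the $x_1$ direction at the origin goes to the $\xi_1$ direction. The two symmetries become anticonformal maps that fix $0$ and $\infty$, so they are the coordinate reflections. In particular $|\xi_j|$ is comparable to $|x_j|$ near $0$. We obtain admissible metrics $g^0$ and $g^1$, with $h_{11}(0)>0$ for the first and $h_{22}(0)>0$ for the second.

Write $g^i=e^{2\varphi_i}g_{\rm round}$. For $0\le\tau\le1$ let
$$\varphi_\tau=(1-\tau)\varphi_0+\tau\varphi_1,\qquad g^\tau=e^{2\varphi_\tau}g_{\rm round}.$$
The function $e^{2\varphi_\tau}K^\tau=1-\Delta\varphi_\tau$ is affine in $\tau$. So the metrics $g^\tau$ are admissible, with uniform constants. By Theorem \ref{t3} their Weyl embeddings are bounded in $C^{2,\alpha}$ for some $\alpha>0$.

By uniqueness, the second fundamental form $h^\tau$ is continuous in $\tau$ and invariant under the reflections. Thus $h^\tau(0)$ is diagonal, and $h^\tau_{11}(0)\,h^\tau_{22}(0)=0$. The sets $\{\tau:h^\tau_{11}(0)>0\}$ and $\{\tau:h^\tau_{22}(0)>0\}$ are open in $[0,1]$, disjoint and nonempty. Hence $h^\tau(0)=0$ for some $\tau$. We fix this metric.

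\medskip
\noindent{\em Step 3: loss of regularity.} Suppose that $X\in C^s$ with $s>1+q$. We may assume $s<n+2$. Let $u$ be the tangent graph at $0$, with axes along the $\xi$ directions.

Take $n+1<s_1<1+q$. By \eqref{hest} with $j=1$, the function $|h|^{1/(s_1-2)}$ is Lipschitz. So $u=O(|x|^{s_1})$, and the Taylor polynomial of $u$ of degree $n+1$ vanishes. Since $u\in C^s$, we get
\begin{equation}\label{flat}
u\le C|x|^s .
\end{equation}

By uniqueness the reflections of the metric are induced by reflections of $\R^3$. Hence $u$ is even in each variable, and the $C^2$ change of coordinates $x\mapsto\xi$ preserves both axes. It follows that $|\xi_j|$ is comparable to $|x_j|$ and that $|\partial\xi_2/\partial x_1|\le C|x_2|$. By \eqref{Kder}, in the $x$ coordinates
$$K\ge c\,x_2^{2n},\qquad|\partial_1\sqrt K|\le C\varrho(x)^{n-1/m}.$$

Let $(\pm a_1,0)$ and $(0,\pm a_2)$ be the points of $\partial S_{3t}$ on the axes. They tend to $0$ with $t$, because $K>0$ away from $0$. The section contains the rhombus with these vertices and lies in $[-a_1,a_1]\times[-a_2,a_2]$. We apply \eqref{vol} to the part of the rhombus where $x_2\ge a_2/2$, and we use \eqref{flat}. This gives
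$$a_1a_2^{n+1}\le Ct,\qquad a_2\ge c\,t^{1/s}.$$
Therefore
$$a_1a_2^{-1/m}\le Ct\,a_2^{-1-q}\le Ct^{2\delta},\qquad2\delta:=1-\frac{1+q}s>0 .$$
So $\varrho\le Ca_2$ on the rectangle $R=[-\frac32a_1,\frac32a_1]\times[-\frac32a_2,\frac32a_2]$, and
\begin{equation}\label{last}
a_2\,a_1^2\,\sup_R|\partial_1\sqrt K|\le C\,(a_1a_2^{n+1})(a_1a_2^{-1/m})\le Ct^{1+2\delta}.
\end{equation}

Fix a small $t$. Let $u_\omega$ be the tangent graphs at $0$ for the metrics of Lemma \ref{approx}, positioned so that the embeddings converge to $X$ in $C^2$. We interchange the two axes and take $\ell=\frac32a_2$ and $r=\frac32a_1$. For small $\omega$, the section of $u_\omega$ of height $3t$ satisfies \eqref{box}. It also satisfies \eqref{thin}, by \eqref{dK}, \eqref{last} and the uniform convergence of the coordinate fields. Proposition \ref{p2} with $\eps=1$ gives
$$(u_\omega)_{11}(0)\ge t^2r^{-2}.$$
Letting $\omega\to0$, we contradict $h(0)=0$. \qed

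\section{Proof of Theorem \ref{t5}}\label{s6}

We may assume that $l=0$. Since $\{u=0\}$ is compact, $S:=\{u<t_*\}$ is compactly contained in $U$ for some $t_*>0$.

The function $f$ is bounded on $S$. So the Legendre transform of $u|_S$ has Monge--Amp\`ere measure at least a positive multiple of Lebesgue measure near $0$. In two dimensions this makes it strictly convex there, by the theorem of Alexandrov and Heinz \cite[Theorem 2.19]{F}. Hence $u$ is differentiable at $x_0$.

Let $u_\omega$ be the convex solution of
$$\det D^2u_\omega=f+\omega\quad\mbox{in }S,\qquad u_\omega=t_*\quad\mbox{on }\partial S .$$
These functions are smooth in $S$ and converge uniformly to $u$ as $\omega\to0^+$ (see \cite{F}). Their right hand sides satisfy \eqref{Aq} with the same constants. Moreover $Du_\omega(x)\to0$ as $(x,\omega)\to(x_0,0)$. So there is $t_0>0$ such that, for $x$ near $x_0$ and $\omega$ small, the section of $u_\omega$ at $x$ of height $3t_0$ lies in $\{u<t_*/2\}$. On that set the $u_\omega$ are uniformly Lipschitz.

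We now apply the argument of Section \ref{s4} to these sections, with the Euclidean metric, $K=f+\omega$, $h=D^2u_\omega$ and $B=0$. The bounds \eqref{cap} were used there for three purposes.

\begin{itemize}
\item They gave \eqref{straight}. This is now trivial, since geodesics are segments.
\item They bounded $B$ and $\Gamma^k_{ij}$. These now vanish.
\item They gave $r(t_1)\ge c$. This now follows from the Lipschitz bound.
\end{itemize}

The bound $|h|\le C$ needed in Step 2 is contained in \eqref{point}. Thus Steps 1--3 bound $u_\omega$ in $C^s$ on a fixed neighborhood of $x_0$, uniformly in $\omega$. Letting $\omega\to0$ proves the theorem. \qed

\end{document}
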